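\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cM{\mathcal{M}}
\def\dist{\operatorname{dist}}

\begin{document}

\title{Hyperbolic Anderson equations with time-independent Gaussian noise: almost sure growth, eventual positivity and localization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the almost sure long time behavior of the wave equation whose potential is a time-independent Gaussian noise, with covariance homogeneous of degree $-\alpha$. First, although there is no maximum principle, the solution is eventually positive, and its logarithm is asymptotic to an explicit multiple of $t(\log t)^{1/(4-\alpha)}$. Second, a wave started from non-negative, compactly supported data concentrates on one shrinking island with high probability, and on at most two islands almost surely. Its profile there solves the variational problem that governs the moments. The results hold in all dimensions under Dalang's condition. After renormalization, they also hold for white and Riesz noises in the whole subcritical range $\alpha<4$, with local averages replacing point values when $\alpha\ge3$. The main new tool is a deterministic theorem on the signs of the terms in the spectral expansion.
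\end{abstract}

\section{Introduction}\label{intro}

The subject of this paper is the pathwise behavior of the hyperbolic Anderson equation
\begin{equation}\label{eq}
\begin{cases}
\dfrac{\partial^2u}{\partial t^2}(t,x)=\Delta u(t,x)+\dot W(x)u(t,x),& (t,x)\in\R^+\times\R^d,\\[2mm]
u(0,x)=1,\qquad \dfrac{\partial u}{\partial t}(0,x)=0,& x\in\R^d.
\end{cases}
\end{equation}
Here $d\ge1$, and $\dot W$ is a centered generalized Gaussian field with covariance
\[
\E\,\dot W(x)\dot W(y)=\gamma(x-y)=\int_{\R^d}e^{i\xi\cdot(x-y)}\mu(d\xi).
\]
We work under either of two assumptions. In both, $\gamma(cx)=c^{-\alpha}\gamma(x)$ for $c>0$.
\begin{enumerate}
\item[(D)] $0<\alpha<2$ and $\mu(d\xi)=|\xi|^{\alpha-d}m(\xi/|\xi|)\,d\xi$, where $m>0$ is even and both $m$ and $1/m$ are integrable on the unit sphere.
\item[(R)] $2\le\alpha<4$, and $\gamma$ is a positive multiple of $|x|^{-\alpha}$ with $\alpha<d$, or of $\delta_0$ with $\alpha=d$.
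\end{enumerate}
In (D), the restriction $\alpha<2$ is Dalang's condition $\int(1+|\xi|^2)^{-1}\mu(d\xi)<\infty$. This case contains the Riesz kernels with $\alpha<2\wedge d$, white noise on the line, and all fractional noises whose Hurst parameters in $(0,1)$ have sum larger than $d-1$. We do not require $\gamma\ge0$. Case (R) contains white noise in dimensions two and three.

The solution is the limit of the classical solutions with potential $\dot W_\varepsilon-c_\varepsilon$, where $\dot W_\varepsilon$ is the noise smoothed by the heat kernel. Under (D) we take $c_\varepsilon=0$, which is the Stratonovich regime. Under (R) the $c_\varepsilon$ are renormalization constants. Details are in Section \ref{s2}.

The known asymptotic results on \eqref{eq} concern moments. For $d\le3$, $\gamma\ge0$ and $\alpha<2$, Chen and Hu \cite{CH} proved that
\begin{equation}\label{ann}
\lim_{t\to\infty}t^{-\frac{4-\alpha}{3-\alpha}}\log\E u^p(t,x)
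=\frac{3-\alpha}{2}\Big(\frac{2p\,\cM^{1/2}}{4-\alpha}\Big)^{\frac{4-\alpha}{3-\alpha}},\qquad p=1,2,\dots,
\end{equation}
where
\begin{equation}\label{M}
\cM=\sup_{g\in W^{1,2}(\R^d),\ \|g\|_2=1}\bigg\{\bigg(\iint\gamma(x-y)g^2(x)g^2(y)\,dx\,dy\bigg)^{1/2}-\int|\nabla g|^2dx\bigg\}.
\end{equation}
The Skorohod version is due to Balan, Chen and Chen \cite{BCC}. Moment asymptotics have since been obtained for rough noise \cite{WXZ}, for fractional equations \cite{GSW} and for time-dependent noise \cite{Chen25,BCW,LC}.

Moments are carried by very rare realizations of the noise, and they do not describe a typical solution. For the parabolic Anderson equation the typical growth is known: the logarithm of the solution is almost surely of order $t(\log t)^{2/(4-\alpha)}$, with an exact constant. See Chen \cite{Chen14}, and \cite{KPZ} for planar white noise. These results rest on the positivity of the heat flow. Moreover, as observed in \cite[Section 3.3]{CH}, the Laplace transform that links the two equations diverges almost surely. To our knowledge, no almost sure lower bound for \eqref{eq} has been proved, nor has it been excluded that $u(t,x)$ vanishes at arbitrarily large times. Our first theorem settles both questions.

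\begin{theorem}\label{th1}
Assume (D) or (R).
\begin{enumerate}
\item[(i)] Let $\alpha<3$ and $x\in\R^d$. Almost surely, $u(t,x)>0$ for all sufficiently large $t$, and
\begin{equation}\label{quenched}
\lim_{t\to\infty}\frac{\log u(t,x)}{t(\log t)^{1/(4-\alpha)}}=(2d)^{\frac1{4-\alpha}}\cM^{1/2}.
\end{equation}
\item[(ii)] For every $\alpha<4$, almost surely, both conclusions hold with $\int u(t,x)\varphi(x)dx$ in place of $u(t,x)$, for all non-negative, compactly supported $\varphi\in L^2(\R^d)\setminus\{0\}$.
\end{enumerate}
\end{theorem}

For white noise, let $k_d$ be the best constant in $\|g\|_4\le k_d\|\nabla g\|_2^{d/4}\|g\|_2^{1-d/4}$. Then $\cM=\sup_{y>0}\{k_d^2y^{d/2}-y^2\}$. On the line $k_1^4=3^{-1/2}$, so that $\cM=(3/16)^{2/3}$; a different numerical value is printed in \cite{CH}.

\begin{corollary}
Let $\dot W$ be standard white noise, and let $x$ and $\varphi$ be as above. Almost surely,
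\begin{align*}
\log u(t,x)&\sim(3/8)^{1/3}\,t(\log t)^{1/3}&&(d=1),\\
\log u(t,x)&\sim k_2^2\,t(\log t)^{1/2}&&(d=2),\\
\log\int u(t,y)\varphi(y)dy&\sim\tfrac{9\sqrt3}{8}\,k_3^4\,t\log t&&(d=3).
\end{align*}
\end{corollary}

Our second theorem is about intermittency in its geometric sense. Formulas like \eqref{ann} are read as evidence that the solution lives on a few small, remote islands. For the parabolic equation on the lattice with i.i.d.\ potential, this picture was established in \cite{GKM} and sharpened to one or two islands in \cite{KLMS,BKS}. We prove the sharp form for the wave equation. Put
\[
\ell_t=(2d\log t)^{1/(4-\alpha)}.
\]
Call $(v_0,v_1)$ \emph{admissible} if $v_0,v_1\in L^2(\R^d)$ are non-negative, compactly supported and not both zero. Let $v$ be the solution of the equation in \eqref{eq} with initial position $v_0$ and initial velocity $v_1$.

\begin{theorem}\label{th2}
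Assume (D) or (R). There is a deterministic compact set $\mathcal K\subset L^1\cap L^2$ of non-negative maximizers of \eqref{M}, and there are random $N_t\in\{1,2\}$, $Z_t^i\in\R^d$ and $g_t^i\in\mathcal K$ ($i\le N_t$), such that
\[
\lim_{t\to\infty}\P\{N_t=1\}=1
\]
and the following statements hold almost surely as $t\to\infty$.
\begin{enumerate}
\item[(i)] $|Z_t^i|=t^{1-o(1)}$ and $|Z_t^i|=o(t)$.
\item[(ii)] For all admissible data there are numbers $a_t^i>0$ such that
\begin{equation}\label{cities}
\Big\|v(t,\cdot)-\sum_{i=1}^{N_t}a_t^i\,g_t^i\big(\ell_t(\cdot-Z_t^i)\big)\Big\|_p=o\big(\|v(t,\cdot)\|_p\big),\qquad p=1,2.
\end{equation}
Moreover, \eqref{quenched} holds with $\|v(t,\cdot)\|_p$ in place of $u(t,x)$.
\end{enumerate}
\end{theorem}

The islands and profiles do not depend on the data. One island does not suffice in the almost sure statement (Remark \ref{two}).

Let us explain the main difficulty. Write $H=\Delta+\dot W$ on a ball containing the base of the light cone, with eigenpairs $(\lambda_k,\phi_k)$. Then
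\[
u(t,x)=\sum_k\cosh(t\sqrt{\lambda_k})\langle\phi_k,1\rangle\phi_k(x).
\]
The highest peak of the potential is typically too far from $x$ to matter. The leading terms therefore come from eigenfunctions that change sign, evaluated deep in their tails, and such terms might cancel.

Theorem \ref{sign} shows that they cannot. We write $\phi_k(x)$ as a positive contribution from its own peak, plus contributions of unknown sign from the \emph{higher} peaks only. Green's function is log-convex in the spectral parameter. This implies that each contribution of the second kind is exponentially smaller than the largest term in the sum. Thus every term that matters is positive.

Several supporting ideas are borrowed. The reduction to local principal eigenvalues is standard in the parabolic theory \cite{GKM,BKS}. The first order asymptotics of the top eigenvalue are known in many of our cases \cite{Chen14,CvZ,HL}, and much more is known for white noise on the line \cite{DL}. We use Agmon's weights \cite{Agmon}, a gap estimate in the manner of Kirsch and Simon \cite{KS}, a quantitative form of the stability of Green's functions under local perturbations \cite{Pin}, and an averaging argument descending from Wegner \cite{Weg}. Our use of Gaussian isoperimetry follows Friz and Oberhauser \cite{FO}. Under (R) we rely on the construction of $H$ by Matsuda and van Zuijlen \cite{MvZ}. Wave equations were solved through the renormalized Hamiltonian in \cite{GUZ}.

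The paper is arranged as follows. Section \ref{s2} constructs the solution. Section \ref{s3} is deterministic and contains the theorem on signs. Section \ref{s4} verifies its hypotheses for the Gaussian noise. Theorems \ref{th1} and \ref{th2} are proved in Sections \ref{s5} and \ref{s6}. Two auxiliary inequalities are left to the appendix.

\section{Anderson Hamiltonian and approximations}\label{s2}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and pairing of $L^2$, and $\|\cdot\|_{s,2}$ for the norm of $W^{s,2}$. Set
\[
\nu=\frac{4-\alpha}{2}\in(0,2),\qquad p_*=\frac{2d}{\alpha}>\frac d2 .
\]
Fix $0<\kappa<1\wedge\nu$, with $\kappa>1/2$ if $\alpha<3$.

\subsection{Cameron--Martin space}

Let $\|\varphi\|_\cH^2=\int|\hat\varphi|^2d\mu$ be the variance of $\langle\dot W,\varphi\rangle$, and let $\cH$ be the completion of $C_c^\infty$ in this norm. The Cameron--Martin norm is
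\[
\|f\|_*=\sup\{\langle f,\varphi\rangle:\ \varphi\in C_c^\infty,\ \|\varphi\|_\cH\le1\}.
\]
Under (R), $\mu$ has the form given in (D) with constant $m$. In both cases $1/m$ is integrable and $\alpha<2d$. The Cauchy--Schwarz inequality in Fourier space and scaling therefore give
\begin{equation}\label{bump}
\|\chi(\cdot/R)\|_*=R^{\alpha/2}\|\chi\|_*<\infty,\qquad\chi\in C_c^\infty .
\end{equation}
If $f=\gamma*\varphi$ with $\varphi\in C_c^\infty$, then $f$ is bounded and smooth, $\|f\|_*=\|\varphi\|_\cH$, and
\begin{equation}\label{CM}
\|(1-\Delta)^{-1}f\|_{C^1}\le C\|f\|_*\ \text{ under (D)},\qquad \|f\|_{p_*}\le C\|f\|_*\ \text{ under (R)}.
\end{equation}
The first bound follows from Cauchy--Schwarz and Dalang's condition. The second is dual to the Hardy--Littlewood--Sobolev inequality, and is trivial for white noise.

There is $\kappa_0<1$ such that
\begin{equation}\label{bil}
\|g_1g_2\|_\cH\le C\|g_1\|_{\kappa_0,2}\|g_2\|_{\kappa_0,2}.
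\end{equation}
Under (D), take $\kappa_0\in(\alpha/2,1)$ and use $|\widehat{g_1g_2}(\xi)|\le C(1+|\xi|)^{-\kappa_0}\|g_1\|_{\kappa_0,2}\|g_2\|_{\kappa_0,2}$. Under (R), take $\kappa_0=\alpha/4$ and use \eqref{CM} with the H\"older and Sobolev inequalities. Hence $\cM<\infty$. Spreading out a test function shows that $\cM>0$.

The substitution $(t,x)\mapsto(ct,cx)$ multiplies the noise, in law, by $c^\nu$, and multiplies $\cM$ by $c^2$. Our assumptions and theorems are invariant under it. So \emph{we assume from now on that $\cM=1$}. Dilating $g$ in \eqref{M} then gives
\begin{equation}\label{var}
s\|g^2\|_\cH-\|\nabla g\|^2\le s^{2/\nu}\|g\|^2,\qquad s>0,\quad g\in W^{1,2}(\R^d).
\end{equation}

\subsection{Regular forms}

\begin{definition}
Let $U$ be a ball. A symmetric form $\cE$ on $L^2(U)$ has coefficients $(h,b,q)$ if its domain is $hW_0^{1,2}(U)$ and
\[
\cE(hg_1,hg_2)=\int_U\big\{h^2\nabla g_1\cdot\nabla g_2+b\cdot\nabla(g_1g_2)+q\,g_1g_2\big\}dx.
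\]
It is $K$-regular if the coefficients can be chosen with $h$ continuous, $K^{-1}\le h\le K$, $|b|\le K$ and $\|q\|_{L^{p_*}(U)}\le K$.
\end{definition}

Write $\cE(w)=\cE(w,w)$. A regular form is closed and bounded below. It defines a self-adjoint operator $H$ with compact resolvent through $\cE(w)=-\langle w,Hw\rangle$. On a smaller ball $U'$ we use the restriction of $\cE$ to functions vanishing outside $U'$, which has the same coefficients. Its operator is $H_{U'}$, and the largest eigenvalue of $H_{U'}$ is $\lambda(U')$. We need three standard facts.

\emph{Positivity.} The domain is stable under $w\mapsto w^+$, and $\cE(w^+,w^-)=0$. So $e^{sH}$ preserves positivity, as does $(\lambda-H)^{-1}$ for $\lambda$ above the spectrum. By the resolvent identity, the resolvent applied to a non-negative function increases with the potential, as long as $\lambda$ stays above the spectrum.

\emph{Localization.} For Lipschitz $\chi$, direct computation gives
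\begin{equation}\label{IMS0}
\cE(\chi w)=\cE(w,\chi^2w)+\int|\nabla\chi|^2w^2 .
\end{equation}
Consequently, if $\sum_i\chi_i^2=1$, then
\begin{equation}\label{IMS}
\cE(w)=\sum_i\cE(\chi_iw)-\int\sum_i|\nabla\chi_i|^2w^2 .
\end{equation}

\emph{Harnack's inequality.} Suppose that the form is $K$-regular on $B(x,2)$ and that $Hw=Pw$ weakly in this ball, where $P$ is a function with $|P|\le4$. Then $w$ is continuous. If also $w\ge0$, then
\begin{equation}\label{har}
\sup_{B(x,1)}w\le C(d,\alpha,K)\inf_{B(x,1)}w .
\end{equation}
Indeed, $w/h$ solves a uniformly elliptic equation in divergence form, with bounded first order coefficients and a potential in $L^{p_*}$, $p_*>d/2$; see \cite{Serrin}. The same holds on smaller balls, so principal eigenfunctions are strictly positive. Along a chain of balls of length $\rho\ge1$, \eqref{har} gives the constant $e^{C\rho}$.

\subsection{Construction of the solution}

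\begin{lemma}\label{coef}
There are constants $c_\varepsilon$ with the following property. On every ball, the form of $\Delta+\dot W_\varepsilon-c_\varepsilon$ with Dirichlet boundary condition has coefficients $(h_\varepsilon,b_\varepsilon,q_\varepsilon)$ that converge in probability, in $C^\kappa\times L^\infty\times L^\infty$, to a limit $(h,b,q)$ with $\inf h>0$. Under (D), $c_\varepsilon=0$ and $h_\varepsilon=1$.
\end{lemma}

\begin{proof}
Assume (D). Since $\int(1+|\xi|^2)^{-a}d\mu<\infty$ for some $a<1$, the stationary Gaussian field $Y=(1-\Delta)^{-1}\dot W$ is $C^1$, and $Y$ and $\nabla Y$ grow at most polynomially. Its smoothing $Y_\varepsilon$ converges to $Y$ locally in $C^1$. Take the coefficients $(1,-\nabla Y_\varepsilon,-Y_\varepsilon)$.

Under (R) we use the following result of \cite{MvZ}, where the ``construction assumption'' of that paper is verified for these noises. There are constants $c_\varepsilon$ and, for each ball, smooth random functions $w_\varepsilon$ such that on this ball, in probability, $w_\varepsilon$ converges in $C^\kappa$ and
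\[
\Xi_\varepsilon=e^{2w_\varepsilon}\big(\dot W_\varepsilon-c_\varepsilon+|\nabla w_\varepsilon|^2+\Delta w_\varepsilon\big)
\]
converges in a H\"older--Besov space of order larger than $-1$. Integration by parts shows that the value of the form at $e^{w_\varepsilon}g$ is $\int(e^{2w_\varepsilon}|\nabla g|^2-\Xi_\varepsilon g^2)$. Apply the result on a larger ball, and let $\chi$ be a smooth cutoff supported there and equal to one on the given ball. Then $Y_\varepsilon=(1-\Delta)^{-1}(\chi\Xi_\varepsilon)$ converges in $C^1$. Take $(e^{w_\varepsilon},-\nabla Y_\varepsilon,-Y_\varepsilon)$.
\end{proof}

Let $H_U$ be the operator with the limiting coefficients. Along a subsequence the coefficients converge almost surely. The approximating forms, viewed as forms in $g\in W_0^{1,2}(U)$, then converge in norm and are uniformly coercive after adding a constant. So the approximating operators are uniformly bounded above and converge to $H_U$ in the norm resolvent sense.

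In particular, $H_U$ does not depend on the choice of coefficients, is consistent under restriction to smaller balls, and is covariant under translations. For each bounded smooth $f$ with $\|f\|_*<\infty$, the laws of $\dot W+f$ and $\dot W$ are equivalent. Passing to the limit gives
\begin{equation}\label{shift}
H_U(\dot W+f)=H_U(\dot W)+f\qquad\text{a.s.}
\end{equation}

Bounded continuous functions of the approximating operators converge strongly, and the smoothed equations have propagation speed one. Hence their solutions converge in probability in $C(\R^+;L^2_{\rm loc})$. The limit $u$ is stationary in $x$, and
\begin{equation}\label{sol}
u(t,\cdot)=\cosh\big(t\sqrt{H_U}\big)\zeta\quad\text{on }B(0,\rho)
\end{equation}
whenever $\zeta\in C_c^\infty(U)$ equals one on $B(0,\rho+t)$. Similarly,
\[
v(t,\cdot)=\cosh\big(t\sqrt{H_U}\big)v_0+\frac{\sinh(t\sqrt{H_U})}{\sqrt{H_U}}\,v_1
\]
if $U$ contains the closed $t$-neighborhood of the support of the data.

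Let $\alpha<3$. By Lemma \ref{max} in the appendix, $x\mapsto u(\cdot,x)$ belongs to $L^2_{\rm loc}(\R^d;C[0,t])$ for every $t$. Lebesgue's differentiation theorem gives, for almost every $x$,
\begin{equation}\label{point}
u(\cdot,x)=\lim_{\rho\to0}\frac1{|B(x,\rho)|}\int_{B(x,\rho)}u(\cdot,y)\,dy\quad\text{locally uniformly in time.}
\end{equation}
By stationarity and Fubini's theorem, the limit exists almost surely for \emph{each} $x$. This defines the continuous process $u(\cdot,x)$ in Theorem \ref{th1}.

Stationarity also turns convergence in $L^2_{\rm loc}$ into convergence in probability of the smoothed solutions at each $(t,x)$. In the setting of \cite{CH}, the same approximations converge to the Stratonovich series \cite[Sections 3.2 and 4]{CH}. So $u$ is a version of the solution constructed there.

\section{Spectral expansion for sparse peaks}\label{s3}

There is no randomness in this section. Fix $K,\varrho\ge1$ and $\eta=1/(2000d)$. Let $L\to\infty$ along a sequence, and set
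\[
D=B(0,3L),\qquad R=e^{\sqrt{\log L}},\qquad\delta=L^{-1/10}.
\]
Note that $R=L^{o(1)}$, while $e^{-cR}$ is smaller than any power of $1/L$.

For each $L$ we are given a regular form on $D$, with operator $H$, and points $z_1,\dots,z_N\in D$. We call $A_j=B(z_j,\varrho)$ an \emph{island}. Put $B_j=B(z_j,R)$ and $\theta_j=\lambda(B_j)$, and let $\psi_j\ge0$ be the normalized principal eigenfunction on $B_j$. For $I\subset\{1,\dots,N\}$ define
\[
H_0=H-2\sum_{j=1}^N\1_{A_j},\qquad H_I=H_0+2\sum_{j\in I}\1_{A_j}.
\]
Thus all islands are suppressed in $H_0$, and those in $I$ are restored in $H_I$. The hypotheses are:
\begin{enumerate}
\item[(H1)] $H\le2$, and the form is $K$-regular on every ball of radius $2$ in $D$.
\item[(H2)] $N\le L^{1/100}$, and the $z_j$ are at distance at least $\sqrt L$ from each other, from $0$ and from $\partial D$.
\item[(H3)] $H_0\le1-2\eta$.
\item[(H4)] $|\theta_i-\theta_j|\ge\delta$ for $i\ne j$.
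\item[(H5)] $\lambda(D)\to1$, and there is $j=j(L)$ with $\theta_j\to1$ and $|z_j|=o(L)$.
\end{enumerate}
We assume (H1)--(H3) throughout the section, and (H4) and (H5) only where stated. Constants $c,C>0$ depend only on $d,\alpha,K,\varrho$. All statements are for large $L$.

\subsection{The top of the spectrum}

\begin{lemma}\label{agmon}
Let $\phi$ be a normalized eigenfunction of $H_I$ with eigenvalue at least $1-\eta$, and let $A=\bigcup_{j\in I}A_j$. With $c_0=\sqrt{\eta/2}$,
\begin{equation}\label{decay}
1\le\int e^{2c_0\dist(x,A)}\phi^2\,dx\le\frac4\eta\int_A\phi^2\le\frac4\eta .
\end{equation}
If $\theta_j\ge1-\eta$, the same holds for $\phi=\psi_j$ and $A=A_j$. In that case $c\le\psi_j\le C$ on $A_j$, and $c\le\|\psi_j\|_1\le C$.
\end{lemma}

\begin{proof}
Let $F=c_0\dist(\cdot,A)$. Apply \eqref{IMS0} to the form of $H_I$ with $\chi=e^F$, and use (H3). This gives
\[
\eta\|e^F\phi\|^2-2\int_A\phi^2\le\int|\nabla F|^2e^{2F}\phi^2\le\frac\eta2\|e^F\phi\|^2,
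\]
which proves \eqref{decay}. The proof for $\psi_j$ is the same, since $H=H_0+2\1_{A_j}$ on $B_j$. The last assertions follow from \eqref{decay} and \eqref{har}.
\end{proof}

\begin{lemma}\label{gap}
There is a constant $\sigma\in(0,\eta/2)$ such that the second eigenvalue of $H_{B_j}$ is at most $\max\{1-\eta,\ \theta_j-3\sigma\}$ for every $j$.
\end{lemma}

\begin{proof}
For $w\in hC_c^\infty(B_j)$, the function $\chi=w/\psi_j$ is bounded, compactly supported and in $W^{1,2}$. The computation \eqref{IMS0} remains valid for $\chi\psi_j$ and gives
\[
\cE(w)+\theta_j\|w\|^2=\int\psi_j^2|\nabla(w/\psi_j)|^2 .
\]
Suppose that the second eigenvalue $\theta'$ is at least $1-\eta$. By Lemma \ref{agmon} and Poincar\'e's inequality on $A_j$,
\[
\cE(w)+\theta_j\|w\|^2\ge c\min_{a\in\R}\int_{A_j}(w-a\psi_j)^2 .
\]
By density this holds on the whole form domain. Choose a normalized $w$ in the span of the first two eigenfunctions with $\int_{A_j}w\psi_j=0$. Then
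\[
1-\eta\le-\cE(w)\le1-2\eta+2\int_{A_j}w^2 .
\]
Hence $\theta_j-\theta'\ge\cE(w)+\theta_j\ge c\int_{A_j}w^2\ge c\eta/2$.
\end{proof}

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $H$, with orthonormal eigenfunctions $\phi_k$. Under (H4) we label the islands so that $\theta_1>\dots>\theta_N$, and we put
\[
n=\#\{k:\ \theta_k\ge1-\sigma\},\qquad H^{(k)}=H_{\{k+1,\dots,N\}}=H-2\sum_{j\le k}\1_{A_j}.
\]

\begin{lemma}\label{top}
Assume (H4) and (H5). Then $\lambda_{n+1}\le1-\sigma+e^{-cR}$. For $k\le n$ and a suitable choice of the sign of $\phi_k$,
\[
0\le\lambda_k-\theta_k\le e^{-cR},\qquad\|\phi_k-\psi_k\|_1+\|\phi_k-\psi_k\|\le e^{-cR},\qquad H^{(k)}\le\lambda_k-\delta/2 .
\]
\end{lemma}

\begin{proof}
The $\psi_j$ have disjoint supports, so $\lambda_k\ge\theta_k$ by the min-max principle.

Given $I$, choose cutoffs with bounded gradients and $\chi_0^2+\sum_{j\in I}\chi_j^2=1$, where $\chi_j$ is supported in $B_j$ and equals one on $B(z_j,R/2)$. The map $w\mapsto(\chi_jw)_{j\in I\cup\{0\}}$ is an isometry, and \eqref{IMS} compares $H_I$ with
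\[
\widetilde H_I=H_0\oplus\bigoplus_{j\in I}H_{B_j}.
\]
Suppose that $k\le N+1$ and that the $k$-th eigenvalue of $H_I$ is at least $1-\eta$. On the span of the first $k$ eigenfunctions, the error term in \eqref{IMS} is at most $e^{-cR}\|w\|^2$ by \eqref{decay}. So the $k$-th eigenvalue of $H_I$ exceeds that of $\widetilde H_I$ by at most $e^{-cR}$.

By (H3), (H5) and Lemma \ref{gap}, the spectrum of $\widetilde H_I$ above $1-2\sigma$ consists only of simple eigenvalues $\theta_j$ with $j\in I$. With $\theta_{N+1}=-\infty$, we obtain
\[
\lambda_k\le\max\{\theta_k,1-2\sigma\}+e^{-cR},\qquad H^{(k)}\le\max\{\theta_{k+1},1-2\sigma\}+e^{-cR}.
\]
This proves the claims on eigenvalues. It also gives $\lambda_k-\lambda_{k+1}\ge\delta/2$ for $k\le n$.

Let $P_k$ and $\widetilde P_k$ be the projections onto the spans of $\phi_1,\dots,\phi_k$ and of $\psi_1,\dots,\psi_k$. Put $m_i=\|\widetilde P_k\phi_i\|^2\in[0,1]$, so that $\sum_im_i=k$. Then
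\[
\sum_{j\le k}\theta_j=\sum_i\lambda_im_i\le\sum_{i\le k}\lambda_i-(\lambda_k-\lambda_{k+1})\sum_{i\le k}(1-m_i).
\]
Thus $\|P_k-\widetilde P_k\|_{\rm HS}^2=2\sum_{i\le k}(1-m_i)\le4N\delta^{-1}e^{-cR}$. Using this for $k$ and $k-1$ gives the $L^2$ bound. The $L^1$ bound follows because $|D|\le CL^d$.
\end{proof}

\subsection{Green's function}

For $\lambda>1-2\eta$, the strength of the connection between the origin and $A_j$ is measured by
\begin{equation}\label{Gamma}
\Gamma_j(\lambda)=\big\langle\1_{B(0,1)},(\lambda-H_0)^{-1}\1_{A_j}\big\rangle
=\int_0^\infty e^{-\lambda s}\big\langle\1_{B(0,1)},e^{sH_0}\1_{A_j}\big\rangle\,ds .
\end{equation}

\begin{lemma}\label{slope}
There is a constant $C_1$ such that, whenever $\theta_j\ge1-\eta/2$,
\begin{gather}
\Gamma_j(\theta_j)\ge e^{-C|z_j|},\qquad\Gamma_j(\lambda)\le e^{-c|z_j|}\quad(\lambda\ge1-\eta),\label{size}\\
0\le\log\Gamma_j(\lambda)-\log\Gamma_j(\lambda')\le C_1|z_j|(\lambda'-\lambda)\quad(1-\eta/2\le\lambda\le\lambda').\label{lip}
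\end{gather}
\end{lemma}

\begin{proof}
Let $w=(\lambda-H_0)^{-1}\1_{A_j}$ and $F=c_0\dist(\cdot,A_j)$. As in Lemma \ref{agmon}, \eqref{IMS0} gives $\frac\eta2\|e^Fw\|^2\le\int_{A_j}w$. So $\|e^Fw\|\le C$, which proves the upper bound in \eqref{size}.

Let $\psi>0$ be the principal eigenfunction of $H_{\{j\}}$ on $D$. Its eigenvalue $\theta$ lies in $[\theta_j,2]$, and
\[
\psi=2(\theta-H_0)^{-1}(\1_{A_j}\psi)\le2\Big(\sup_{A_j}\psi\Big)(\theta-H_0)^{-1}\1_{A_j}.
\]
A Harnack chain along the segment from $z_j$ to $0$ gives $\psi\ge e^{-C|z_j|}\sup_{A_j}\psi$ on $B(0,1)$. Hence $\Gamma_j(\theta_j)\ge\Gamma_j(\theta)\ge e^{-C|z_j|}$.

By \eqref{Gamma}, $\Gamma_j$ is the Laplace transform of a non-negative function, so $\log\Gamma_j$ is convex and decreasing. By \eqref{size}, its chord over $[1-\eta,1-\eta/2]$ has slope at least $-2C|z_j|/\eta$. Convexity gives \eqref{lip}.
\end{proof}

The next lemma says that restoring the lower islands changes Green's function very little on the scale $e^L$.

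\begin{lemma}\label{restore}
Assume (H4) and (H5). Let $k\le n$, and let $0\le f\in L^2$ be supported in $B(0,R)$. Then, almost everywhere in $D$,
\[
(\lambda_k-H_0)^{-1}f\le(\lambda_k-H^{(k)})^{-1}f\le(C/\delta)^N(\lambda_k-H_0)^{-1}f .
\]
\end{lemma}

\begin{proof}
We restore the islands $k+1,\dots,N$ one at a time. Let $H'$ and $H''=H'+2\1_{A_i}$ be two consecutive operators. Both are at most $\lambda_k-\delta/2$. Put $w'=(\lambda_k-H')^{-1}f$ and $w''=(\lambda_k-H'')^{-1}f$. The identity
\[
w''=w'+2(\lambda_k-H'')^{-1}(\1_{A_i}w')
\]
shows that $w''\ge w'\ge0$ and that $\|w''\|_{L^2(A_i)}\le(1+4/\delta)\|w'\|_{L^2(A_i)}$. Since $f$ vanishes near $A_i$, Harnack's inequality applies there to both functions. So $w''\le\Theta w'$ on $A_i$, where $\Theta=C/\delta\ge1$.

The function $w=w''-\Theta w'$ satisfies
\[
(\lambda_k-H')w=2\1_{A_i}w''-(\Theta-1)f,
\]
and $w^+=0$ on $A_i$. Testing against $w^+$ gives $\frac\delta2\|w^+\|^2\le0$. Thus $w''\le\Theta w'$ in all of $D$.
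\end{proof}

\subsection{Signs in the spectral expansion}

Let $\tau\in[L,2L]$. For an island with $\theta_j\ge1-\eta/2$, define its \emph{score}
\[
S_j(\tau)=\tau\sqrt{\theta_j}+\log\Gamma_j(\theta_j).
\]
Such an island is \emph{eligible} if, in addition, $C_1|z_j|\le L/100$. Under (H4) and (H5), put $S(\tau)=\max_{k\le n}S_k(\tau)$.

\begin{theorem}\label{sign}
Assume (H1)--(H5). Uniformly in $\tau\in[L,2L]$ we have $S(\tau)=(1+o(1))\tau$. Moreover, for all such $\tau$, all $k\le n$ and all $x\in B(0,R)$,
\begin{equation}\label{main}
e^{S_k(\tau)-\sqrt L}-e^{S(\tau)-L^{4/5}}\le\cosh\big(\tau\sqrt{\lambda_k}\big)\phi_k(x)\le e^{S_k(\tau)+\sqrt L}+e^{S(\tau)-L^{4/5}}.
\end{equation}
\end{theorem}

\begin{proof}
The first claim follows from (H5) and \eqref{size}.

Let $f$ be a bounded probability density supported in $B(0,R)$, and let $w=(\lambda_k-H^{(k)})^{-1}f\ge0$. Since $(\lambda_k-H^{(k)})\phi_k=2\sum_{j\le k}\1_{A_j}\phi_k$, we have
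\begin{equation}\label{rep}
\langle f,\phi_k\rangle=2\int_{A_k}w\phi_k+2\sum_{j<k}\int_{A_j}w\phi_k .
\end{equation}
On each $A_j$, Harnack's inequality makes $w$ comparable to $\int_{A_j}w$. Together with Lemmas \ref{agmon} and \ref{top}, this gives
\begin{equation}\label{parts}
\int_{A_k}w\phi_k\ge c\int_{A_k}w,\qquad\Big|\int_{A_j}w\phi_k\Big|\le C\int_{A_j}w\quad(j\le k).
\end{equation}
By Lemma \ref{restore}, $\int_{A_j}w$ is within a factor $(C/\delta)^N$ of $\langle f,(\lambda_k-H_0)^{-1}\1_{A_j}\rangle$. By a Harnack chain in $B(0,R)$, the latter is within a factor $e^{CR}$ of $\Gamma_j(\lambda_k)$. By \eqref{lip} and Lemma \ref{top}, replacing $\lambda_k$ with $\theta_k$ changes $\log\Gamma_j(\lambda_k)$ and $\tau\sqrt{\lambda_k}$ by $o(1)$. Therefore
\begin{equation}\label{term}
\cosh\big(\tau\sqrt{\lambda_k}\big)\int_{A_j}w=\exp\big\{\tau\sqrt{\theta_k}+\log\Gamma_j(\theta_k)+O(L^{1/4})\big\},\qquad j\le k .
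\end{equation}
For $j=k$ the exponent is $S_k(\tau)+O(L^{1/4})$. For $j<k$ we claim that
\begin{equation}\label{dom}
\tau\sqrt{\theta_k}+\log\Gamma_j(\theta_k)\le S(\tau)-L^{9/10}/4 .
\end{equation}
If $j$ is not eligible, then $|z_j|\ge cL$. By \eqref{size}, the left side of \eqref{dom} is then at most $(1+o(1))\tau-cL$, which suffices. If $j$ is eligible, we use \eqref{lip}, (H4) and $\theta_k<\theta_j\le2$:
\[
S_j(\tau)-\tau\sqrt{\theta_k}-\log\Gamma_j(\theta_k)\ge(\theta_j-\theta_k)\Big(\frac L3-\frac L{100}\Big)\ge\frac{L^{9/10}}4 .
\]
This proves \eqref{dom}.

Combining \eqref{rep}--\eqref{dom} gives \eqref{main} with $\langle f,\phi_k\rangle$ in place of $\phi_k(x)$. Let $f$ concentrate at $x$, and use the continuity of $\phi_k$.
\end{proof}

\section{Islands of the Gaussian field}\label{s4}

Let $T\to\infty$ along the powers of $2$, and put
\[
\ell=\ell_T,\qquad L=\ell T,\qquad V(y)=\ell^{-2}\dot W(y/\ell).
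\]
In the variables $(\tau,y)=(\ell t,\ell x)$, the time interval $[T,2T]$ becomes $[L,2L]$ and the potential becomes $V$. By homogeneity, $V$ has the law of $(2d\log T)^{-1/2}\dot W$.

From now on $H$, $\cE$ and $\lambda(\cdot)$ refer to the operator of Section \ref{s2} written in the variable $y$ and divided by $\ell^2$. Formally $H=\Delta+V$. Probabilities bounded by $L^{-c}$ are summable in $T$, so the Borel--Cantelli lemma applies to them.

\subsection{Local structure and eigenvalue tails}

\begin{lemma}\label{dec}
Fix $r,s>0$, $\vartheta\in(0,1/2)$ and $\varphi\in C_c^\infty$. For $z,z'\in\Z^d$, the following holds outside an event of probability at most $L^{-ds^2+o(1)}$, uniformly in $z,z'$. There is a bounded smooth $f$ with $\|f\|_*\le s$ such that, for each $y\in\{z,z'\}$:
\begin{enumerate}
\item[(i)] the form on $B(y,r)$ is $K(r,s)$-regular, with $\|h-1\|_{C^\kappa}\le\vartheta$;
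\item[(ii)] $\big|\cE(hg)-\|\nabla g\|^2+\langle f,g^2\rangle\big|\le C(1+s)\vartheta\|g\|_{1,2}^2$ for all $g\in W_0^{1,2}(B(y,r))$, with $C$ independent of $r,s,\vartheta$;
\item[(iii)] $|\langle V-f,\varphi(\cdot-y)\rangle|\le\vartheta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $(h_0,b_0,q_0)$ be the coefficients given by Lemma \ref{coef} on the unit ball, before rescaling. For $\ell>r$, the rescaled form on $B(0,r)$ has coefficients
\[
(h,b,q)=\bigg(\frac{h_0(\cdot/\ell)}{h_0(0)},\ \frac{b_0(\cdot/\ell)}{\ell\,h_0(0)^2},\ \frac{q_0(\cdot/\ell)}{\ell^2h_0(0)^2}\bigg).
\]
With probability tending to one, $\|h-1\|_{C^\kappa}$, $\|b\|_\infty$, $\|q\|_\infty$ and $|\langle V,\varphi\rangle|$ are all at most $\vartheta$. Let $\mathcal A$ be the intersection of the translates of this event to $z$ and to $z'$. Its probability tends to one, uniformly in $z,z'$.

Apply Lemma \ref{borell} to $(2d\log T)^{1/2}V$ with $a=s(2d\log T)^{1/2}$. Outside an event of the stated probability, $V-f\in\mathcal A$ for some $f$ with $\|f\|_*\le s$. Here $f$ belongs to a fixed countable subset of $\gamma*C_c^\infty$, so \eqref{shift} gives $H(V)=H(V-f)+f$ almost surely.

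Let $(h,b,q)$ now be the coefficients of $H(V-f)$ on $B(y,r)$ provided by $\mathcal A$. Under (D) we have $h=1$, and $H(V)$ has coefficients $(1,b-\nabla Y,q-Y)$ with $Y=(1-\Delta)^{-1}f$. Under (R), $H(V)$ has coefficients $(h,b,q-fh^2)$, and $\int|f|g^2\le Cs\|g\|_{1,2}^2$. In both cases (i) and (ii) follow from \eqref{CM}, and (iii) holds by the definition of $\mathcal A$.
\end{proof}

We shall use (ii) as follows. By \eqref{var}, $\langle f,g^2\rangle\le\frac12\|\nabla g\|^2+C_s\|g\|^2$. Let $\vartheta$ be small in terms of $s$. If $w$ is in the form domain on $B(y,r)$, with $\|w\|=1$ and $\cE(w)\le0$, then $g=(w/h)/\|w/h\|$ satisfies
\begin{equation}\label{transfer}
\|g\|_{1,2}\le C_s,\qquad\|g-w\|\le C\vartheta,\qquad\langle f,g^2\rangle-\|\nabla g\|^2\ge-\cE(w)-C_s\vartheta .
\end{equation}

For large $r$ there is a partition $\sum_{z\in\Z^d}\chi_z^2=1$ with $\chi_z\in C_c^\infty(B(z,r))$ and $\sum_z|\nabla\chi_z|^2\le C_dr^{-2}$. By \eqref{IMS}, for every ball $U$,
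\begin{equation}\label{cover}
\lambda(U)\le\max\big\{\lambda(B(z,r)):\ z\in\Z^d,\ B(z,r)\cap U\ne\emptyset\big\}+C_dr^{-2}.
\end{equation}
This remains true after a bounded potential is added to $H$. Fix a large $r_0$ with $C_dr_0^{-2}\le\eta$.

\begin{lemma}\label{tails}
\begin{enumerate}
\item[(i)] For fixed $r,a>0$, we have $\P\{\lambda(B(z,r))\ge a\}\le L^{-da^\nu+o(1)}$.
\item[(ii)] There is $r_1$ such that, for large $L$ and all $z,z'\in\Z^d$ with $|z-z'|\ge r_1$,
\[
\P\big\{\lambda(B(z,r_0))\wedge\lambda(B(z',r_0))\ge1-3\eta\big\}\le L^{-2d+1/100}.
\]
\item[(iii)] If $0<\beta\le1$ and $a>\beta^{1/\nu}$, then $\P\{\lambda(B(0,3L^\beta))\ge a\}\le L^{-c}$ for some $c>0$ and all large $L$.
\item[(iv)] If $0<a<1$, there are $\beta<1$, $r$ and $c>0$ such that, for large $L$, with probability at least $1-L^{-c}$ some $z$ with $|z|\le L^\beta$ satisfies $\lambda(B(z,r))\ge a$.
\end{enumerate}
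\end{lemma}

\begin{proof}
(i) Take $s^2<a^\nu$ and $\vartheta$ small. Suppose that the conclusion of Lemma \ref{dec} holds and that $\lambda(B(z,r))\ge a$. Then \eqref{transfer} and \eqref{var} give $a-C_s\vartheta\le s^{2/\nu}$, a contradiction. Now let $s^2\uparrow a^\nu$.

(ii) Put $s_1^2=(1-4\eta)^\nu\ge1-8\eta$. Choose $s^2<2s_1^2$ with $ds^2>2d-1/100$, and choose $\vartheta$ so small that $C_s\vartheta\le\eta$. Suppose that the conclusion of Lemma \ref{dec} holds and that both eigenvalues are at least $1-3\eta$. Then \eqref{transfer} provides functions $g_1,g_2$ in the two balls, and \eqref{var} with $s_1$ shows that $\langle f,g_i^2\rangle\ge s_1\|g_i^2\|_\cH$. With $e_i=g_i^2/\|g_i^2\|_\cH$ we get
\[
4s_1^2\le\langle f,e_1+e_2\rangle^2\le s^2\big(2+2\langle e_1,e_2\rangle_\cH\big).
\]
Translated back to the origin, the $e_i$ lie in a fixed compact subset of $\cH$, by Rellich's theorem and \eqref{bil}. Since $\mu$ has a density, the Riemann--Lebesgue lemma shows that $\langle e_1,e_2\rangle_\cH\to0$ uniformly as $|z-z'|\to\infty$. For large $r_1$ this contradicts $s^2<2s_1^2$.

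(iii) Combine (i), \eqref{cover} with large $r$, and a union bound.

(iv) Choose $\beta<1$, $r$, $a'>a$ and a normalized $g\in C_c^\infty(B(0,r))$ such that $\sqrt\beta\,\|g^2\|_\cH-\|\nabla g\|^2>a'$. Consider the Gaussian variables
\[
X_z=\langle V,g^2(\cdot-z)\rangle,\qquad z\in M\Z^d,\quad|z|\le L^\beta .
\]
Their variance is $\|g^2\|_\cH^2/(2d\log T)$. By the Riemann--Lebesgue lemma, their correlations are as small as we wish if the integer $M$ is large. The Sudakov--Fernique comparison with independent variables then gives $\liminf\E\max_zX_z>a'+\|\nabla g\|^2$. By Gaussian concentration, $\max_zX_z\ge a'+\|\nabla g\|^2$ with probability at least $1-L^{-c}$.

With similar probability, Lemma \ref{dec} with $s=2$ and $\varphi=g^2$ applies at all these sites. At a maximizing site, its parts (ii) and (iii) give $\lambda(B(z,r))\ge a'-O(\vartheta)$. Take $\vartheta$ small.
\end{proof}

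\subsection{Geometry of the high sites}

Call $z\in\Z^d$ \emph{high} if $|z|\le3L+r_0$ and $\lambda(B(z,r_0))\ge1-3\eta$. Lemma \ref{tails}(i) and the choice of $\eta$ give, for large $L$,
\begin{equation}\label{rare}
\P\{\lambda(B(z,r_0))\ge1-4\eta\}\le L^{-d+1/200}.
\end{equation}
There are a constant $K$ and an event $\mathcal G$, with $\P(\mathcal G)\ge1-L^{-c}$, on which:
\begin{enumerate}
\item[(a)] (H1) holds;
\item[(b)] there are at most $L^{1/100}$ high sites, and none is within $\sqrt L$ of $0$ or of $\partial D$;
\item[(c)] no two high sites have distance in $[r_1,\sqrt L]$.
\end{enumerate}
For (a), use Lemma \ref{tails}(iii), and Lemma \ref{dec} with $s=2$ and $r=2+\sqrt d$. For (b), use \eqref{rare}, Markov's inequality and a union bound over $O(L^{d-1/2})$ sites. For (c), sum Lemma \ref{tails}(ii) over $O(L^{3d/2})$ pairs.

On $\mathcal G$, the relation $|z-z'|<r_1$ is an equivalence relation on the high sites. Let $z_1,\dots,z_N$ be the lexicographically smallest points of the classes, and let $\varrho=r_0+r_1$. Then (H2) holds.

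If $z$ is high, then $B(z,r_0)$ lies inside an island, so $H_0\le0$ on this ball. If $z$ is not high, then $H_0\le1-3\eta$ on $B(z,r_0)$. Thus \eqref{cover} gives (H3).

Almost surely $\mathcal G$ occurs for all large $T$, and (H5) holds as well. Indeed, $\limsup\lambda(D)\le1$ by Lemma \ref{tails}(iii). For $1-2\eta<a<1$, the ball in Lemma \ref{tails}(iv) meets some island $A_j$, by (H3). It is therefore contained in $B_j$, so that $\theta_j\ge a$ and $|z_j|\le2L^\beta$. Let $a\uparrow1$ along a sequence.

\subsection{Absence of ties}

Say that some eligible islands are \emph{tied at time} $\tau$ if their scores at time $\tau$ differ pairwise by at most $L^{3/4}$.

\begin{lemma}\label{ties}
Let $\tau_0\in[L,2L]$ be deterministic. With probability at least $1-L^{-c}$, uniformly in $\tau_0$, the event $\mathcal G$ occurs and:
\begin{enumerate}
\item[(i)] (H4) holds;
\item[(ii)] no two eligible islands are tied at time $\tau_0$;
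\item[(iii)] no three eligible islands are tied at any time in $[L,2L]$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof islands are labeled by their centers. For $z\in\Z^d\cap D$, let $E_z$ be the set of potentials in $\mathcal G$ for which $z$ is the center of an island $j$ and at least one of the following occurs:
\begin{enumerate}
\item[(1)] $|\theta_j-\theta_i|<\delta$ for some $i\ne j$;
\item[(2)] $j$ and some $i\ne j$ are eligible and tied at time $\tau_0$;
\item[(3)] $j$ and some $i,k$ with $\theta_i>\theta_j>\theta_k$ are eligible and tied at some time in $[L,2L]$.
\end{enumerate}
It suffices to show that $\P\{V\in E_z\}\le CL^{-d-1/40}$.

Take $\chi\in C_c^\infty(B(0,2))$ with $0\le\chi\le1$ and $\chi=1$ on $B(0,1)$. Put $M=\lfloor L^{1/20}\rfloor$ and
\[
V_s=V+s\,\chi\big((\cdot-z)/R\big),\qquad s\in\{0,\delta,\dots,(M-1)\delta\}.
\]
We first show that at most $4L^{1/50}$ of these potentials lie in $E_z$.

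Suppose that $V_s,V_{s'}\in E_z$ with $s<s'$, and use primes for the quantities attached to $V_{s'}$. The two potentials have the same high sites outside $B(z,2R+r_0)$. For each of them, all high sites inside this ball belong to the class of $z$. So they have the same islands. By \eqref{shift},
\[
\theta_j'=\theta_j+s'-s,\qquad\theta_i'=\theta_i\quad(i\ne j).
\]
Hence, for a given $i$, (1) occurs for at most two values of $s$.

Next, $H_0'-H_0$ is a potential with values in $[0,s'-s]$. Therefore
\[
\Gamma_l'(\lambda+s'-s)\le\Gamma_l(\lambda)\le\Gamma_l'(\lambda)\quad\text{for every island }l .
\]
Suppose that $j$ and $i\ne j$ are eligible for both potentials. Then \eqref{lip} yields
\[
S_i'(\tau)\le S_i(\tau)+(s'-s)\frac L{100},\qquad S_j'(\tau)\ge S_j(\tau)+(s'-s)\Big(\frac L3-\frac L{100}\Big).
\]
Consequently
\begin{equation}\label{move}
S_j'(\tau)-S_i'(\tau)\ge S_j(\tau)-S_i(\tau)+L^{9/10}/4,\qquad\tau\in[L,2L].
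\end{equation}
So, for a given $i$, (2) occurs for at most one value of $s$.

Suppose that (3) occurs for both $s$ and $s'$ with the same $i,k$. Choose $\omega\in(0,1)$ with $\sqrt{\theta_j}=\omega\sqrt{\theta_i}+(1-\omega)\sqrt{\theta_k}$. Then $S_j-\omega S_i-(1-\omega)S_k$ does not depend on $\tau$. Because of the tie, it is at least $-L^{3/4}$. By \eqref{move},
\[
S_j'(\tau)-\omega S_i'(\tau)-(1-\omega)S_k'(\tau)>L^{3/4}\quad\text{for all }\tau\in[L,2L].
\]
This contradicts the tie for $V_{s'}$.

Altogether, at most $3N+N^2\le4L^{1/50}$ of the $V_s$ lie in $E_z$. If any of them does, then for $V$ itself $\lambda(B(z,r_0))\ge1-3\eta-M\delta\ge1-4\eta$. By \eqref{rare},
\begin{equation}\label{sum}
\sum_s\P\{V_s\in E_z\}\le4L^{1/50}L^{-d+1/200}.
\end{equation}

By the Cameron--Martin theorem, the law of $V_s$ has density $\exp\{X-\frac12\E X^2\}$ with respect to that of $V$. Here $X$ is centered Gaussian, and \eqref{bump} gives
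\[
\E X^2=2d(\log T)\,s^2R^\alpha\|\chi\|_*^2\le L^{-1/20}.
\]
The density is at least $1/2$ outside an event of probability at most $\exp\{-cL^{1/20}\}$. Hence
\[
\P\{V\in E_z\}\le2\,\P\{V_s\in E_z\}+\exp\{-cL^{1/20}\}.
\]
Average over the $M$ values of $s$ and use \eqref{sum}. Since $\frac1{50}+\frac1{200}-\frac1{20}=-\frac1{40}$, the required bound follows.
\end{proof}

In summary, almost surely, (H1)--(H5) and Lemma \ref{ties}(iii) hold along all large dyadic $T$. We work on this event in the next two sections.

\section{Proof of Theorem \ref{th1}}\label{s5}

Let $t\in[T,2T]$ and $\tau=\ell t$. Then $\tau\sim t\ell_t$ uniformly. Choose a smooth $\zeta$ with $0\le\zeta\le1$ and $|\nabla\zeta|\le1$, equal to one on $B(0,3L-\sqrt L/2)$ and supported in $B(0,3L-\sqrt L/4)$. By \eqref{sol}, for almost every $y\in B(0,R)$,
\[
u(t,y/\ell)=u^\sharp(\tau,y)+u^\flat(\tau,y).
\]
Here $u^\sharp$ and $u^\flat$ are the sums of $\cosh(\tau\sqrt{\lambda_k})\langle\phi_k,\zeta\rangle\phi_k(y)$ over $k\le n$ and over $k>n$, respectively.

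Since $\zeta=1$ on each $B_k$, Lemmas \ref{agmon} and \ref{top} give $c\le\langle\phi_k,\zeta\rangle\le C$ for $k\le n$. Summing \eqref{main} with these weights gives
\begin{equation}\label{sharp}
e^{S(\tau)-2\sqrt L}\le u^\sharp(\tau,y)\le e^{S(\tau)+2\sqrt L},\qquad y\in B(0,R).
\end{equation}
Thus $u^\sharp$ is positive on $B(0,R)$ and equals $e^{(1+o(1))\tau}$ there, uniformly.

By Lemma \ref{top}, $\lambda_{n+1}\le(1-\sigma/3)^2$. Therefore
\[
\|u^\flat(\tau,\cdot)\|\le CL^{d/2}e^{(1-\sigma/3)\tau}.
\]
As $R/\ell\to\infty$, every compact set is eventually contained in $B(0,R/\ell)$. Integrating against $\varphi$ proves part (ii).

Now let $\alpha<3$, and fix $\beta\in(1/2,\kappa)$. Use a periodic partition of unity to split $\zeta$ into $O(L^d)$ pieces, each supported in a ball $B(z,1+\sqrt d)$ with $z\in\Z^d$. Almost surely, for all large $T$, Lemma \ref{dec}(i) with $s=2$ and $r=2+\sqrt d$ applies at all these sites. Lemma \ref{max}(i) and the triangle inequality give
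\[
\sum_k(1+|\lambda_k|)^\beta\langle\phi_k,\zeta\rangle^2\le CL^{2d}.
\]
Define
\[
u_T^*(y)=\sup_{L\le\tau\le2L}e^{-(1-\sigma/4)\tau}|u^\flat(\tau,y)| .
\]
Applying Lemma \ref{max}(ii) on unit time intervals, we get $\|u_T^*\|\le L^Ce^{-\sigma L/12}$. Hence $\sum_T\int u_T^*(\ell_Tx)^2dx<\infty$, and so $u_T^*(\ell_Tx)\to0$ for almost every $x$.

Together with \eqref{sharp}, this shows that almost surely the conclusions of part (i) hold for almost every $x$. By \eqref{point}, their validity at $x$ is a measurable property of the translated field $u(\cdot,x+\cdot)$. Its probability does not depend on $x$, and by Fubini's theorem it equals one. This proves part (i). \qed

\section{Proof of Theorem \ref{th2}}\label{s6}

We first identify the profiles. By \eqref{decay}, there is a deterministic $C_2$ such that
\begin{equation}\label{tight}
\int e^{2c_0|y|}g^2(y)\,dy\le C_2
\end{equation}
for $g=\psi_j(z_j+\cdot)$, whenever $\theta_j\ge1-\eta$. Let $\mathcal K$ be the set of non-negative maximizers of \eqref{M} that satisfy \eqref{tight}.

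A maximizing sequence for \eqref{M} is bounded in $W^{1,2}$, by \eqref{var} with $s=2$. If it is tight in $L^2$, then a subsequence converges in $L^2$, in $W^{\kappa_0,2}$, and weakly in $W^{1,2}$. By \eqref{bil} and lower semicontinuity, the limit is a maximizer. Under \eqref{tight}, convergence in $L^2$ implies convergence in $L^1$. In particular, $\mathcal K$ is compact in $L^1\cap L^2$.

\begin{lemma}\label{shape}
Almost surely, for every sequence of islands with $T\to\infty$ and $\theta_j\to1$, the distance in $L^1\cap L^2$ from $\psi_j(z_j+\cdot)$ to $\mathcal K$ tends to zero.
\end{lemma}

\begin{proof}
Fix rational parameters $s\in(1,2)$, $r$ large and $\vartheta$ small. Almost surely, for all large $T$, the conclusion of Lemma \ref{dec} holds at every $z\in\Z^d\cap D$.

Let $\chi\in C_c^\infty(B(z_j,r))$ equal one on $B(z_j,r/2)$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/r$. Put $w=\chi\psi_j/\|\chi\psi_j\|$. By \eqref{IMS0} and \eqref{decay},
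\[
-\cE(w)\ge\theta_j-Cr^{-2},\qquad\|w-\psi_j\|\le Ce^{-cr}.
\]
Then \eqref{transfer} gives a normalized $g$ with
\[
\|g-\psi_j\|\le C(\vartheta+e^{-cr}),\qquad\|g^2\|_\cH-\|\nabla g\|^2\ge\theta_j-C(\vartheta+r^{-2}+s-1).
\]
Let $s\to1$, $r\to\infty$ and $\vartheta\to0$ sufficiently slowly with $T$. The functions $g(z_j+\cdot)$ form a tight maximizing sequence, whose $L^2$ distance to $\psi_j(z_j+\cdot)$ tends to zero. By the preceding paragraph, every subsequence of $\psi_j(z_j+\cdot)$ has a further subsequence that converges in $L^1\cap L^2$ to an element of $\mathcal K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
Let $t\in[T,2T)$ and $\tau=\ell t$. Call $k\le n$ a \emph{contender} if $S_k(\tau)\ge S(\tau)-L^{3/4}$. By \eqref{size} and Theorem \ref{sign}, every contender satisfies
\[
\tau\sqrt{\theta_k}-c|z_k|\ge(1-o(1))\tau .
\]
With (H5), this shows that $\theta_k\to1$ and $|z_k|=o(L)$, uniformly over contenders. In particular, contenders are eligible and tied.

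By Lemma \ref{ties}(iii), almost surely there are at most two contenders for all large $t$. By Lemma \ref{ties}(ii) with $\tau_0=\ell t$, there is exactly one with probability tending to one.

Let $N_t$ be the number of contenders. Let the $Z_t^i$ be the corresponding points $z_k/\ell$, and let $g_t^i$ be a measurably chosen nearest point of $\mathcal K$ to $\psi_k(z_k+\cdot)$. Make an arbitrary fixed choice whenever this construction fails or produces more than two contenders.

We have seen that $|Z_t^i|=o(t)$. By Lemma \ref{tails}(iii), almost surely $\limsup\lambda(B(0,3L^\beta))<1$ for every rational $\beta\in(0,1)$. As $\theta_k\to1$, contenders eventually satisfy $|z_k|\ge L^\beta$. This proves (i).

For (ii), expand $v(t,\cdot/\ell)=\sum_ka_k\phi_k$. For $k\le n$,
\[
a_k=\cosh\big(\tau\sqrt{\lambda_k}\big)\langle\phi_k,f_k\rangle,\qquad
f_k=v_0(\cdot/\ell)+\frac{\tanh(\tau\sqrt{\lambda_k})}{\ell\sqrt{\lambda_k}}\,v_1(\cdot/\ell).
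\]
For large $T$, the function $f_k$ is non-negative and supported in $B(0,R)$, and its integral lies in $[L^{-1},L]$. By \eqref{main}:
\begin{itemize}
\item $a_k>0$ for every contender;
\item the largest coefficient $a^*$ of a contender satisfies $|\log a^*-S(\tau)|\le2\sqrt L$;
\item $|a_k|\le\exp\{S(\tau)-L^{3/4}/2\}$ for every other $k\le n$.
\end{itemize}
The sum over $k>n$ has $L^2$ norm at most $L^Ce^{(1-\sigma/3)\tau}$. All these functions are supported in $D$, so passing from $L^2$ to $L^1$ costs a factor $CL^{d/2}$. Using Lemma \ref{top}, we obtain
\begin{equation}\label{modes}
\Big\|v(t,\cdot/\ell)-\sum_{k\text{ contender}}a_k\psi_k\Big\|_p=o(a^*),\qquad p=1,2 .
\end{equation}
The $\psi_k$ have disjoint supports, and their norms are bounded above and below. Hence $\|v(t,\cdot/\ell)\|_p$ is comparable to $a^*=e^{(1+o(1))\tau}$. This gives the growth rate of $\|v(t,\cdot)\|_p$.

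By Lemma \ref{shape}, we may replace $\psi_k$ by $g_t^i(\cdot-z_k)$ in \eqref{modes}. Finally, $\ell_t/\ell\to1$, and dilations act continuously on $L^1\cap L^2$, uniformly on the compact set $\mathcal K$. Returning to the variable $x$ gives \eqref{cities}.
\end{proof}

\begin{remark}\label{two}
Almost surely, for all admissible data,
\[
\liminf_{t\to\infty}\ \sup_{x\in\R^d}\ \frac{1}{\|v(t,\cdot)\|^2}\int_{B(x,1)}v^2(t,y)\,dy\le\frac12 .
\]
Suppose not. Then for all large $t$ some ball $B(x_t,1)$ carries more than half of the mass. The estimate \eqref{modes} holds on the closed interval $[T,2T]$. It shows that $x_t$ is within distance $2$ of exactly one of the points $z_j/\ell$.

Two balls that each carry more than half of the mass must intersect, and $v$ is continuous in $L^2$. So the index $j$ is locally constant in $t$, and hence constant on $[T,2T]$. It follows that $|x_{2T}-x_T|\le4$, and therefore $|x_T|=O(\log T)$. This contradicts $|z_j|\ge\sqrt L$.
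\end{remark}

\section{Appendix}

\subsection{Gaussian isoperimetry with countably many shifts}

Identity \eqref{shift} holds almost surely for each fixed shift. We therefore need the following form of Borell's inequality. Let $\varphi_i\in C_c^\infty$ be an orthonormal basis of $\cH$. Let $\mathcal Q$ be the set of finite rational combinations of the functions $f_i=\gamma*\varphi_i$.

\begin{lemma}\label{borell}
If $\P\{\dot W\in\mathcal A\}>1/2$ and $a>1$, then
\[
\P\big\{\dot W-f\in\mathcal A\text{ for some }f\in\mathcal Q\text{ with }\|f\|_*\le a\big\}\ge1-e^{-(a-1)^2/2}.
\]
\end{lemma}

\begin{proof}
The function $F(\omega)=a\wedge\inf\{\|f\|_*:\ f\in\mathcal Q,\ \omega-f\in\mathcal A\}$ is measurable and vanishes on $\mathcal A$. It satisfies $|F(\omega+f)-F(\omega)|\le\|f\|_*$ for $f\in\mathcal Q$.

Let $X_i=\langle\dot W,\varphi_i\rangle$. The field $\dot W-\sum_{i\le k}X_if_i$ is independent of $X_1,\dots,X_k$. So $F_k=\E[F(\dot W)\mid X_1,\dots,X_k]$ is given by a bounded measurable function on $\R^k$ that is $1$-Lipschitz under rational translations. Its mollifications are $1$-Lipschitz, so it has a $1$-Lipschitz version.

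By martingale convergence, $F_k\to F(\dot W)$ almost surely. The median of $F_k$ is thus at most $1/2$ for large $k$. Gaussian concentration \cite{Ledoux} gives $\P\{F_k\ge a-1/2\}\le e^{-(a-1)^2/2}$. Letting $k\to\infty$, we obtain the same bound for $\P\{F(\dot W)=a\}$.
\end{proof}

\subsection{A maximal inequality in time}

\begin{lemma}\label{max}
Let $1/2<\beta<\kappa$. Let $(\lambda_k,\phi_k)$ be the eigenpairs of a regular form on a ball $U$.
\begin{enumerate}
\item[(i)] Suppose that on $B(z,r+1)\subset U$ the form is $K$-regular with $\|h\|_{C^\kappa}\le K$. Then, for $\zeta\in C_c^\infty(B(z,r))$,
\[
\sum_k(1+|\lambda_k|)^\beta\langle\phi_k,\zeta\rangle^2\le C\|\zeta\|_{C^1}^2 .
\]
Here $C$ depends only on $d,\alpha,\beta,\kappa,K,r$ and an upper bound for $\lambda_1$.
\item[(ii)] Let $\lambda>0$ and $w(\tau,x)=\sum_{\lambda_k\le\lambda}a_k\cosh(\tau\sqrt{\lambda_k})\phi_k(x)$, where $\sum_k(1+|\lambda_k|)^\beta a_k^2<\infty$. Then $w$ has a version that is continuous in $\tau$ for almost every $x$. For every $\tau_0\ge0$,
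\[
\int_U\sup_{\tau_0\le\tau\le\tau_0+1}w^2(\tau,x)\,dx\le C_\beta\,e^{2(\tau_0+2)\sqrt\lambda}\sum_k(1+|\lambda_k|)^\beta a_k^2 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\chi\in C_c^\infty(B(z,r+1))$ equal one on $B(z,r)$. The map $g\mapsto h\chi g$ is bounded from $L^2(\R^d)$ to $L^2(U)$. It is also bounded from $W^{1,2}(\R^d)$ to the form domain, which is the domain of $(1+|H|)^{1/2}$. By interpolation, it is bounded from $W^{\beta,2}(\R^d)$ to the domain of $(1+|H|)^{\beta/2}$. Apply this to $g=\zeta/h$. This function is compactly supported and of class $C^\kappa$, so it lies in $W^{\beta,2}$.

(ii) Let $\chi\in C_c^\infty(\tau_0-1,\tau_0+2)$ be a translate of a fixed cutoff, equal to one on $[\tau_0,\tau_0+1]$. Interpolating between $L^2(\R)$ and $W^{1,2}(\R)$ gives
\[
\big\|\chi\cosh\big(\cdot\sqrt{\lambda_k}\big)\big\|_{\beta,2}^2\le C(1+|\lambda_k|)^\beta e^{2(\tau_0+2)\sqrt\lambda},\qquad\lambda_k\le\lambda .
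\]
By orthonormality of the $\phi_k$,
\[
\int_U\|\chi\,w(\cdot,x)\|_{\beta,2}^2\,dx=\sum_{\lambda_k\le\lambda}a_k^2\,\big\|\chi\cosh\big(\cdot\sqrt{\lambda_k}\big)\big\|_{\beta,2}^2 .
\]
Since $\beta>1/2$, the space $W^{\beta,2}(\R)$ embeds into the bounded continuous functions, and the claim follows.
\end{proof}

\end{document}
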